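\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{enumitem}

\setlist[enumerate,1]{label=(\arabic*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{note}{Note}
\newtheorem*{nota}{Notation}

\newcommand{\res}{\mathord{\upharpoonright}}
\newcommand{\forces}{\Vdash}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\KO}{\mathcal{O}}
\newcommand{\Ax}{\mathrm{Ax}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\cat}{{}^\frown}
\newcommand{\AD}{\mathsf{AD}}
\newcommand{\ZF}{\mathsf{ZF}}
\newcommand{\DCR}{\mathsf{DC}_{\mathbb{R}}}

\title{On Martin's conjecture for order-preserving functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

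\begin{document}

\maketitle

\begin{abstract}
We prove the second part of Martin's conjecture for all order-preserving functions: under $\ZF+\AD+\DCR$, the increasing order-preserving functions on the Turing degrees are prewellordered by comparison on a cone, and the successor of a function is its jump. Together with the theorem of Lutz and Siskind on the first part, this settles the order-preserving case of the conjecture. The same prewellordering theorem holds for the arithmetic and the hyperarithmetic degrees. The proof builds countably many coding requirements into Kumabe--Slaman forcing, and iterates the resulting forcing along an infinite descending sequence.
\end{abstract}

\section*{Introduction}

A \textbf{cone} is a set of reals of the form $\{x\in 2^\omega : x\geq_T z\}$. Martin \cite{Martin} showed that, under the axiom of determinacy, every set of reals closed under $\equiv_T$ contains a cone or is disjoint from one. It is therefore natural to compare functions on the degrees by their behavior on a cone. A function $f:2^\omega\to 2^\omega$ is \textbf{Turing invariant} if $x\equiv_T y$ implies $f(x)\equiv_T f(y)$, and \textbf{order-preserving} if $x\leq_T y$ implies $f(x)\leq_T f(y)$. It is \textbf{increasing} if $f(x)\geq_T x$ on a cone. Martin's conjecture makes two assertions, both under determinacy:
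\begin{enumerate}
\item A Turing invariant function is increasing, or has constant degree on a cone.
\item The increasing Turing invariant functions are prewellordered by the relation ``$f(x)\leq_T g(x)$ on a cone'', and the successor of $f$ is $x\mapsto f(x)'$.
\end{enumerate}
See Marks, Slaman and Steel \cite{MSS} for a survey.

The second assertion also makes sense for arithmetic reducibility $\leq_a$ and hyperarithmetic reducibility $\leq_h$. We denote the three jump operators by
\[
K_T(x)=x',\qquad K_a(x)=x^{(\omega)},\qquad K_h(x)=\KO^x .
\]
For $r\in\{T,a,h\}$, let $\F_r$ be the set of functions $f:2^\omega\to2^\omega$ for which there is a $z$ such that
\[
z\leq_T x\leq_T y\quad\Longrightarrow\quad x\leq_r f(x)\leq_r f(y),
\]
and write $f\preceq_r g$ if $f(x)\leq_r g(x)$ on a cone. A set closed under $\equiv_r$ contains a Turing cone iff it contains an $r$-cone. So $\F_r$ includes all the functions that are increasing and order-preserving in the sense of the $r$ degrees, and on these $\preceq_r$ is the usual order.

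\section{Preliminaries}

Work on Martin's conjecture has concentrated on two classes of functions. For the uniformly invariant functions, it was proved by Steel \cite{Steel} and by Slaman and Steel \cite{SlamanSteel}. For the order-preserving functions, the first part was proved by Lutz and Siskind \cite{LutzSiskind}; see also Yu \cite{Yu}. Slaman and Steel \cite{SlamanSteel} proved the second part for \emph{Borel} order-preserving functions, using versions of the Posner--Robinson theorem \cite{PosnerRobinson} for iterates of the jump. The version for the hyperjump (Woodin \cite{Woodin}; see also \cite{JananthanSimpson}) shows that the remaining increasing order-preserving functions lie above the hyperjump \cite[\S1.1]{MSS}. Lutz and Siskind have announced partial results beyond the hyperjump, which use mouse operators \cite{LutzTalk,SiskindTalk}. We prove the second part with no bound on the complexity of the functions.

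\begin{thm}[$\ZF+\AD+\DCR$]\label{main}
For each $r\in\{T,a,h\}$, the relation $\preceq_r$ prewellorders $\F_r$, and the successor of $f$ is $K_r\circ f$.
\end{thm}

Combining the case $r=T$ with \cite[Theorem 4.8]{LutzSiskind} gives the following.

\begin{cor}[$\ZF+\AD+\DCR$]
Martin's conjecture, restricted to order-preserving functions, is true.
\end{cor}

We do not show that order-preserving functions are equivalent to uniformly invariant ones, which would be a case of Steel's stronger conjecture \cite{Steel}. Indeed, we never compare a function with a previously known jump operator. Theorem \ref{main} is instead deduced from a simultaneous Posner--Robinson theorem, in which the functions are arbitrary.

\begin{thm}[$\ZF+\AD+\DCR$]\label{chain}
Let $z$ be a real and let $(f_j)_{j\in\omega}$ be a sequence of functions from $2^\omega$ to $2^\omega$. There are a countable limit ordinal $\delta$, reals $x_0\geq_T x_1\geq_T\cdots$ all computing $z$, and reals $E_{n,\beta}\geq_T x_n$ for $n\in\omega$ and $\beta<\delta$, with the following properties. Call the least $\beta$ with $X\leq_T E_{n,\beta}$, if there is one, the $n$-level of $X$.
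\begin{enumerate}
\item The degree of $E_{n,\beta}$ is strictly increasing in $\beta$, $E_{n,\beta+1}\equiv_T (E_{n,\beta})'$, and $\beta<\omega_1^{E_{n,\beta}}$.
\item If $m>n$ and $X$ has $m$-level $\beta$, then $X\oplus x_n\equiv_T E_{n,\beta}$.
\item Each $f_j(x_n)$ has an $n$-level $\beta_{j,n}$. For all $j$ and $n$, there are infinitely many $m$ with $\beta_{j,m}=\beta_{j,n}$.
\end{enumerate}
\end{thm}

To see the point, suppose $f_j\in\F_T$, with $z$ as in the definition, and let $\beta=\beta_{j,0}=\beta_{j,m}$ with $m>0$. Then
\[
f_j(x_0)\leq_T E_{0,\beta}\equiv_T f_j(x_m)\oplus x_0\leq_T f_j(x_0).
\]
So the values of such functions at $x_0$ lie in a single wellordered set of degrees.

Our main tool is Kumabe--Slaman forcing \cite{ShoreSlaman}, used in the manner of Barnes \cite{Barnes}. To code a real $B$ into the join of the generic with a real $A$ that cannot be avoided, Barnes restricts the forcing: axioms applying to $A$ must be correct about $B$, and $A$ may not enter the side conditions. He bounds the complexity of the restricted forcing relation. He then proves a compatibility lemma, which lets one functional be generic for countably many forcings at once (for related lemmas see \cite{ShoreSlaman,ReimannSlaman}). We impose restrictions of this kind at every level of a transfinite hierarchy, and what is coded along a real of level $\beta$ is the $\beta$th level of the hierarchy over the generic itself. Sections 2--4 carry this out.

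One generic extension is not enough, since the level of the value of $f_j$ may rise when we pass to the extension. In Section 5 we therefore iterate the forcing along a descending sequence. Illfounded iterations have been studied for other forcings, for instance by Kanovei \cite{Kanovei}, and the use of category on such sequences recalls the Martin--Monk proof that the Wadge order is wellfounded \cite[21.15]{Kechris}. In Section 6 we choose a hierarchy long enough to capture the $f_j$.

We work in $\ZF+\DCR$ throughout, and use $\AD$ only in the last two sections. From it we need Martin's cone theorem, the Baire property of all subsets of Polish spaces, and the countability of wellorderable sets of reals. We also need Martin's lemma that, if a cone is covered by countably many sets, then one of them contains all paths through some pointed perfect tree \cite[Lemma 3.5]{MSS}. (A perfect tree is pointed if each of its paths computes it.)

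\section{The hierarchy and the notion of forcing}

Until Section 6 we fix the following \textbf{data}: a real $z$, a countable limit ordinal $\delta$, injections $\iota_\beta:\beta\to\omega$ for $\beta<\delta$, and a function $H:\delta\to2^\omega$. Our definitions also involve reals $a_\beta$ for $\beta<\delta$. These are arbitrary for now, and will be determined from the data in Lemma \ref{parameters}.

An \textbf{axiom} is a pair $(\sigma,\rho)$ of binary strings, read as ``on oracles extending $\sigma$, output $\rho$''. It \textbf{applies to} a real $X$ if $\sigma\subset X$. Let $\Ax$ be the set of axioms and let $\X=(\Ax^\omega)^\omega$. We identify a member of $\X$ with a real coding its graph. The shift $S:\X\to\X$ is given by $(Sx)(n)=x(n+1)$, and $y\cat w$ is the point $x$ with $x(0)=y$ and $Sx=w$. As usual, $X'=\{e:\Phi_e^X(e){\downarrow}\}$.

\begin{defn}[Facts and the hierarchy]
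We define maps $E_\beta:\X\to2^\omega$ by recursion on $\beta<\delta$. An \textbf{elementary fact} is a triple $(n,i,u)\in\omega^2\times\Ax$, and it is true of $x$ if $x(n)(i)=u$. A \textbf{fact of rank} $\gamma<\delta$ is a pair $(\gamma,e)$ with $e\in\omega$, and it is true of $x$ if $e\notin E_\gamma(x)'$.

For $\beta\leq\delta$, a \textbf{$\beta$-description} is a finite set $\Gamma$ of facts, each elementary or of rank less than $\beta$. A \textbf{description} is a $\delta$-description. We write $[\Gamma]$ for the set of points of which all these facts are true.

For $\beta<\delta$, we code $\beta$-descriptions by numbers, using $\iota_\beta$ for the ordinals. Let $F_\beta(x)$ be the set of codes of $\beta$-descriptions true of $x$, and put
\[
E_\beta(x)=a_\beta\oplus F_\beta(x).
\]
\end{defn}

For $\beta\leq\delta$, let $\tau_\beta$ be the topology on $\X$ with basis the sets $[\Gamma]$, for $\Gamma$ a $\beta$-description. By induction, $E_\gamma$ is $\tau_\gamma$-continuous, and so a fact of rank $\gamma$ defines a set that is $\tau_\gamma$-closed and $\tau_{\gamma+1}$-clopen. Every $\tau_\beta$ is therefore Polish \cite[13.2, 13.3]{Kechris}.

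\begin{nota}
The \textbf{level} $\ell_w(X)$ of a real $X$ over $w\in\X$ is the least $\beta$ such that $X\leq_T E_\beta(w)$, if there is one. A description $\Gamma$ \textbf{guarantees} $\rho\subset E_\beta$ if it includes a $\beta$-description $\Delta$ such that $\rho\subset E_\beta(x)$ for every $x\in[\Delta]$.
\end{nota}

For each $w\in\X$ we define a forcing that adds a sequence $y$ of axioms. The facts to be forced concern the point $y\cat w$, while levels are always taken over $w$.

\begin{defn}[Conditions]
A \textbf{$w$-condition} is a triple $p=(s_p,D_p,A_p)$, where the \textbf{stem} $s_p$ is a finite sequence of axioms, $D_p$ and $A_p$ are disjoint finite sets of reals, and every member of $A_p$ has a level over $w$. Let
\[
p\res\gamma=(s_p,\;D_p,\;\{X\in A_p:\ell_w(X)\leq\gamma\}),
\]
and let $\Q_\gamma$ be the set of $w$-conditions with $p=p\res\gamma$. For $Y\subseteq A_p$, let
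\[
p^Y=(s_p,\;D_p\cup Y,\;A_p\setminus Y).
\]
\end{defn}

The members of $D_p$ are the usual Kumabe--Slaman side conditions: no further axiom may apply to them. Axioms may still apply to a member of $A_p$, but their outputs must be correct.

\begin{defn}[Extension and forcing]\label{forcingdef}
Let $p$ and $q$ be $w$-conditions.
\begin{enumerate}
\item $p$ forces $(0,i,u)$ if $i<|s_p|$ and $s_p(i)=u$. It forces $(n+1,i,u)$ if $w(n)(i)=u$.
\item $p\forces\Gamma$ if $p$ forces each fact in $\Gamma$. We write $p\forces\rho\subset E_\beta$ if $p$ forces a $\beta$-description guaranteeing $\rho\subset E_\beta$. We write $p\forces e\in E_\beta'$ if $p\forces\rho\subset E_\beta$ for some $\rho$ with $\Phi_e^\rho(e){\downarrow}$.
\item $q\leq p$ if $s_p\subseteq s_q$, $D_p\subseteq D_q$, $A_p\subseteq A_q$, and every \textbf{new} axiom $(\sigma,\rho)$, meaning every entry of $s_q$ beyond $s_p$, satisfies the following:
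\begin{enumerate}[label=(\alph*)]
\item it applies to no member of $D_p$;
\item if it applies to $X\in A_p$, then $q\forces\rho\subset E_{\ell_w(X)}$.
\end{enumerate}
\item $p$ forces $(\gamma,e)$ if there is no $q\in\Q_\gamma$ with $q\leq p\res\gamma$ and $q\forces e\in E_\gamma'$.
\end{enumerate}
\end{defn}

\begin{note}
This is a recursion on $\gamma$. Forcing for $\gamma$-descriptions determines the order on $\Q_\gamma$, and together they determine forcing for facts of rank $\gamma$. These notions depend only on the $a_\eta$ with $\eta\leq\gamma$.
\end{note}

\begin{lem}\label{basic}
\begin{enumerate}
\item Whether $p$ forces a given $\beta$-description is unaffected by deleting members of $A_p$ of level at least $\beta$.
\item If $q\leq p$, then $q\res\gamma\leq p\res\gamma$.
\item The relation $\leq$ is transitive, and if $q\leq p$, then $q$ forces every fact that $p$ forces.
\end{enumerate}
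\end{lem}

\begin{proof}
The forcing of $(\gamma,e)$ depends only on $p\res\gamma$, which gives (1). Clause (2) follows, since an axiom applying to a real of level $\eta\leq\gamma$ is justified by an $\eta$-description.

For (3), use induction on $\gamma$. Elementary facts clearly persist under extension. If $\gamma$-descriptions persist, then $\leq$ is transitive on $\Q_\gamma$, and so by (2) facts of rank $\gamma$ persist. Once all facts persist, $\leq$ is transitive everywhere.
\end{proof}

In particular, enlarging $D_p$ and $A_p$ while keeping them disjoint gives an extension, and so preserves everything forced. We use this without comment.

\section{The complexity of forcing}

Our aim in this section is to choose the $a_\beta$ so that forcing a $\Pi^0_1$ statement about $E_\beta(y\cat w)$ is itself $\Pi^0_1$ in $E_\beta(w)$ and the side conditions.

\begin{nota}
An \textbf{index set} is a finite set $I\subseteq\delta\times\omega$. Let $V(I)$ be the set of $w$ such that, for every $(\gamma,e)\in I$, the function $\Phi_e^{E_\gamma(w)}$ is a real of level $\gamma$ over $w$. For $w\in V(I)$, let $A_I(w)$ be the set of these reals. We call $I$ \textbf{$\beta$-low} if $\gamma+2\leq\beta$ for every $(\gamma,e)\in I$.
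\end{nota}

\begin{defn}[Tame ordinals]
An ordinal $\beta<\delta$ is \textbf{tame} if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item $a_\beta$ computes $z$, $H(\beta)$, and the range of $\iota_\beta$ with the ordering induced from $\beta$.
\item $E_\beta(x)$ computes $E_\beta(Sx)$, uniformly in $x\in\X$. It also computes $E_\gamma(x)'$ for $\gamma<\beta$, uniformly in $x$ and $\iota_\beta(\gamma)$.
\item Let $s$ be a stem, $I$ an index set whose ordinals are at most $\beta$, and $e,k\in\omega$. There is a $\Pi^0_1$ predicate $\pi$ such that, for all $w\in V(I)$ and all reals $X_1,\dots,X_k\notin A_I(w)$,
\[
(s,\{X_1,\dots,X_k\},A_I(w))\text{ forces }(\beta,e)\iff\pi(E_\beta(w),X_1,\dots,X_k).
\]
\end{enumerate}
\end{defn}

Tameness of $\beta$ depends only on the $a_\gamma$ with $\gamma\leq\beta$. In Lemmas \ref{avoid}--\ref{open}, \emph{we assume that every ordinal less than $\beta$ is tame.}

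\subsection*{Compatibility between levels}

We first show that a real of high level is never needed as a side condition to force a fact of low rank.

\begin{lem}\label{avoid}
Suppose $(s,D,A)$ forces a $\beta$-description $\Gamma$, and $Y$ is a finite set of reals of level at least $\beta$. Then $(s,D',A)\forces\Gamma$ for some finite $D'$ disjoint from $A\cup Y$.
\end{lem}

\begin{proof}
We may treat the facts in $\Gamma$ separately and take the union of the resulting sets. Elementary facts do not depend on $D$, so consider $(\gamma,e)$ with $\gamma<\beta$. Let $k=|D|$, and let $c\subseteq2^\omega$ be a clopen set that includes $A$ and misses $D$. By Lemma \ref{basic}(1) and (T3) for $\gamma$,
\[
P=\{(X_1,\dots,X_k)\in(2^\omega\setminus c)^k:(s,\{X_1,\dots,X_k\},A)\text{ forces }(\gamma,e)\}
\]
is a nonempty $\Pi^0_1(E_\gamma(w))$ class.

Let $X\in Y$ and $1\leq i\leq k$. By compactness, the projection of $P$ to the $i$th coordinate is a $\Pi^0_1(E_\gamma(w))$ class. It is not $\{X\}$, because $X\nleq_T E_\gamma(w)$. So intersecting $P$ with a suitable clopen set leaves a nonempty $\Pi^0_1(E_\gamma(w))$ class on which $X_i\neq X$. Repeat this for each of the finitely many pairs $(X,i)$, and take any member of the final class.
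\end{proof}

The next lemma is our form of Barnes's compatibility lemma.

\begin{lem}\label{compat}
Let $p$ be a condition and $Y\subseteq A_p$. Suppose the members of $Y$ have level at least $\beta$, and the members of $A_p\setminus Y$ have level at most $\beta$. If $r\leq p^Y$ and $r\forces e\in E_\beta'$, then there is a $q\leq p$ with $A_q=A_r\cup Y$ and $q\forces e\in E_\beta'$.
\end{lem}

\begin{proof}
Finitely many descriptions witness that $r\forces e\in E_\beta'$ and that $r\leq p^Y$. Their union $\Gamma$ is a $\beta$-description forced by $r$. By Lemma \ref{avoid}, there is a $D'$ disjoint from $A_r\cup Y$ with $(s_r,D',A_r)\forces\Gamma$. Put
\[
q=(s_r,\;D_p\cup D',\;A_r\cup Y).
\]
This is a condition, since $D_p$ misses both $A_r$ and $Y$, and it forces $\Gamma$. No new axiom applies to a member of $D_p\cup Y$, and those applying to members of $A_p\setminus Y$ are justified by $\Gamma$. Hence $q\leq p$.
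\end{proof}

\begin{lem}\label{lower}
Suppose $p$ forces a $\beta$-description $\Gamma$, $Y\subseteq A_p$, and $\ell_w(X)+1\geq\beta$ for all $X\in Y$. Then $p^Y\forces\Gamma$.
\end{lem}

\begin{proof}
Let $(\gamma,e)\in\Gamma$. All members of $Y$ have level at least $\gamma$; let $Y_0$ consist of those of level exactly $\gamma$. Then $p^Y\leq(p\res\gamma)^{Y_0}$, so it is enough to show that the latter condition forces $(\gamma,e)$. If it does not, it has an extension in $\Q_\gamma$ forcing $e\in E_\gamma'$. By Lemma \ref{compat}, applied at $\gamma$, so does $p\res\gamma$. This contradicts $p\forces\Gamma$.
\end{proof}

\subsection*{Choosing the parameters}

Lemma \ref{lower} lets us confine attention to $\beta$-low index sets when searching for a condition that forces a $\beta$-description. This matters because of the first clause of the next lemma.

\begin{lem}\label{open}
\begin{enumerate}
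\item If $J$ is $\beta$-low, then $V(J)$ is $\tau_\beta$-open.
\item Let $s$ be a stem, $c\subseteq 2^\omega$ a clopen set, $I$ an index set with ordinals less than $\beta$, and $\Gamma$ a $\beta$-description. There is a $\tau_\beta$-open set $U(s,c,I,\Gamma)$ such that a point $w\in V(I)$ belongs to it iff $A_I(w)\subseteq c$ and $(s,D,A_I(w))\forces\Gamma$ for some finite $D$ disjoint from $c$.
\end{enumerate}
These sets are defined from the data and $(a_\gamma)_{\gamma<\beta}$ alone.
\end{lem}

\begin{proof}
(1) Let $(\gamma,e)\in J$. The requirement on $w$ is that $\Phi_e^{E_\gamma(w)}$ be a real, and that for all $\eta<\gamma$ and all $i$ there be an $n$ at which $\Phi_i^{E_\eta(w)}$ does not converge to the same value. By (T1) and (T2) for $\gamma$, this is a fixed $\Pi^0_2$ property of $E_\gamma(w)$. By (T2) for $\gamma+1$, it is a fixed $\Pi^0_1$ property of $E_{\gamma+1}(w)$. So it is expressed by a fact of rank $\gamma+1<\beta$.

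(2) Witnesses $D$ for the separate facts in $\Gamma$ can be combined by taking their union. So it suffices to find an open set for each fact, and one for the requirement $A_I(w)\subseteq c$, and then intersect. The latter requirement says that, for each $(\gamma,e)\in I$, the machine $\Phi_e^{E_\gamma(w)}$ produces a string all of whose extensions lie in $c$. This is open. Forcing an elementary fact is a $\tau_0$-clopen property of $w$.

For $(\gamma,e)\in\Gamma$ and $k\in\omega$, let $\pi_k$ be the predicate of least index given by (T3) for $\gamma$, $s$, $e$, $k$, and the part of $I$ with ordinals at most $\gamma$. The set we need is
\[
\bigcup_{k}\{w:(\exists X_1,\dots,X_k\in2^\omega\setminus c)\;\pi_k(E_\gamma(w),X_1,\dots,X_k)\}.
\]
By compactness, each set in this union is defined by a $\Pi^0_1$ property of $E_\gamma(w)$, and hence by a fact of rank $\gamma$.
\end{proof}

\begin{lem}\label{parameters}
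There is a sequence $(a_\beta)_{\beta<\delta}$, uniformly definable from the data, for which every $\beta<\delta$ is tame.
\end{lem}

\begin{proof}
Suppose that $(a_\gamma)_{\gamma<\beta}$ has been defined and that every $\gamma<\beta$ is tame. The \textbf{table} of a family $(O_i)$ of $\tau_\beta$-open sets, indexed by numbers, is the set of codes of pairs $(\Gamma,i)$ with $\Gamma$ a $\beta$-description and $[\Gamma]\subseteq O_i$. If $a_\beta$ computes the table, then ``$x\in O_i$'' is $\Sigma^0_1$ in $E_\beta(x)$, uniformly in $x$ and $i$.

Let $a_\beta$ be the join of the objects in (T1) with the tables of the following families:
\begin{gather*}
\emptyset,\qquad\{x:\rho\subset F_\beta(x)\},\qquad\{x:\rho\subset F_\beta(Sx)\},\\
\{x:\rho\subset E_\gamma(x)\},\qquad\{x:\rho\subset E_\gamma(x)'\},\qquad V(J),\qquad U(s,c,I,\Gamma).
\end{gather*}
Here $\rho$ ranges over strings, $\gamma<\beta$, and the last two families are those of Lemma \ref{open}. All parameters are coded using $\iota_\beta$. None of these sets depends on $a_\beta$, and all are $\tau_\beta$-open. For the third family, note that $S$ is $\tau_\beta$-continuous: by (T2) for $\gamma<\beta$, a fact of rank $\gamma$ about $Sx$ is equivalent to a fact of rank $\gamma$ about $x$.

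Now (T1) and (T2) hold for $\beta$. Moreover, $a_\beta$ can decide whether a $\beta$-description guarantees $\rho\subset E_\gamma$, for each $\gamma\leq\beta$. For $\gamma<\beta$ it uses the fourth table. For $\gamma=\beta$ it uses the first two tables, and compares the appropriate half of $\rho$ with $a_\beta$ itself.

It remains to prove (T3). Fix $s,I,e,k$, and let $I^-$ be the part of $I$ with ordinals less than $\beta$. Let $w\in V(I)$, and let $p=(s,D,A)$ be a condition with $A=A_I(w)$ and $D=\{X_1,\dots,X_k\}$. We claim that $p$ fails to force $(\beta,e)$ iff there are a stem $t\supseteq s$, a clopen set $c$, a $\beta$-low index set $J$, and a $\beta$-description $\Gamma$ such that:
\begin{enumerate}[label=(\roman*)]
\item $w\in V(J)\cap U(t,c,I^-\cup J,\Gamma)$;
\item $A_J(w)\cap D=\emptyset$, and no axiom of $t$ beyond $s$ applies to a member of $D$;
\item if an axiom $(\sigma,\rho)$ of $t$ beyond $s$ applies to $X\in A$, then $\Gamma$ guarantees $\rho\subset E_{\ell_w(X)}$;
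\item $\Gamma$ guarantees $\rho\subset E_\beta$ for some $\rho$ with $\Phi_e^\rho(e){\downarrow}$.
\end{enumerate}
By the choice of $a_\beta$, the existence of such objects is a $\Sigma^0_1$ property of $(E_\beta(w),X_1,\dots,X_k)$, with an index independent of $w$ and the $X_i$. So the claim gives (T3).

Suppose first that $q\in\Q_\beta$ extends $p$ and forces $e\in E_\beta'$. Let $t=s_q$, and let $\Gamma$ be the union of the descriptions witnessing these two assertions. Let $J$ index the members of $A_q$ whose level $\gamma$ satisfies $\gamma+2\leq\beta$. Then (ii)--(iv) hold. Put $B=A_{I^-\cup J}(w)$ and $Y=A_q\setminus B$. By Lemma \ref{lower}, the condition $q^Y=(t,D_q\cup Y,B)$ forces $\Gamma$. So (i) holds for any clopen $c$ that includes $B$ and misses $D_q\cup Y$.

Conversely, assume (i)--(iv), and put $B=A_{I^-\cup J}(w)$. By (i), some condition $(t,D',B)$ forces $\Gamma$. The members of $A\setminus B$ have level $\beta$, so by Lemma \ref{avoid} we may take $D'$ disjoint from $A\cup B$. By (ii), $q=(t,D\cup D',A\cup B)$ is then a condition. It lies in $\Q_\beta$ and forces $\Gamma$. By (ii) and (iii) it extends $p$, and by (iv) it forces $e\in E_\beta'$.
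\end{proof}

From now on we use this sequence $(a_\beta)$, so the lemmas of this section hold for all $\beta<\delta$.

\section{Coding into every join}

Fix $w\in\X$. We show that a single $y$ performs the Posner--Robinson coding for all the reals that have a level over $w$. Say that $p$ \textbf{decides} $(\beta,e)$ if $p$ forces $(\beta,e)$ or $p\forces e\in E_\beta'$.

\begin{lem}\label{decide}
For all $\beta<\delta$ and $e\in\omega$, every condition has an extension deciding $(\beta,e)$.
\end{lem}

\begin{proof}
Let $p=(s,D,A)$, and let $Y$ consist of the members of $A$ of level greater than $\beta$, so that $p^Y\in\Q_\beta$. Suppose $p^Y$ forces $(\beta,e)$. By Lemma \ref{avoid}, applied at $\beta+1$, so does $(s,D',A\setminus Y)$ for some $D'$ disjoint from $A$. Then $(s,D\cup D',A)$ is as required. Otherwise, some $r\leq p^Y$ forces $e\in E_\beta'$, and Lemma \ref{compat} applies.
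\end{proof}

A descending sequence $(p_i)$ of conditions is \textbf{deciding} if its stems have unbounded length and every $(\beta,e)$ is decided by some term. Its \textbf{outcome} is $y\cat w$, where $y=\bigcup_i s_{p_i}$. A stem can always be lengthened by an axiom that applies to no member of $D_p\cup A_p$. So every condition begins a deciding sequence.

\begin{lem}\label{truth}
A fact is true of the outcome $x$ of a deciding sequence $(p_i)$ iff some $p_i$ forces it. Likewise, $\rho\subset E_\beta(x)$ iff $p_i\forces\rho\subset E_\beta$ for some $i$.
\end{lem}

\begin{proof}
The first assertion is clear for elementary facts. Suppose it holds for all facts of rank less than $\beta$. Since $E_\beta$ is $\tau_\beta$-continuous, the second assertion follows for $\beta$. Thus $e\in E_\beta(x)'$ iff some term forces $e\in E_\beta'$.

No condition $p$ forces both $(\beta,e)$ and $e\in E_\beta'$, as we see by taking $q=p\res\beta$ in Definition \ref{forcingdef}(4). Since some term decides $(\beta,e)$, and forcing persists, the first assertion holds for $(\beta,e)$.
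\end{proof}

\begin{lem}\label{codestep}
If $X\in A_p$ and $n\in\omega$, then the stem of some $r\leq p$ contains, at a position at least $n$, an axiom $(\sigma,\rho)$ with $\sigma\subset X$ and $|\rho|\geq n$.
\end{lem}

\begin{proof}
Let $\beta=\ell_w(X)$. By Lemma \ref{truth}, there is a $q\leq p$ with $|s_q|\geq n$ that forces a $\beta$-description $\Gamma$ guaranteeing $\rho\subset E_\beta$, for some $\rho$ of length $n$. Choose $\sigma\subset X$ that is an initial segment of no other member of $D_q\cup A_q$. Let $t$ be $s_q$ followed by $(\sigma,\rho)$. Then
\[
(t,D_q,A_q\setminus\{X\})\leq(s_q,D_q,A_q\setminus\{X\}),
\]
and the condition on the right forces $\Gamma$ by Lemma \ref{basic}(1). Hence $r=(t,D_q,A_q)$ forces $\Gamma$. This justifies the new axiom, so $r\leq q$.
\end{proof}

\begin{defn}[Generic sequences]
A deciding sequence $(p_i)$ with outcome $y\cat w$ is \textbf{generic} if
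\begin{itemize}
\item every real with a level over $w$ has a finite variant in $\bigcup_iA_{p_i}$, and
\item for each $X\in\bigcup_iA_{p_i}$ and each $n$, there is an axiom $(\sigma,\rho)$ in $y$, at a position at least $n$, with $\sigma\subset X$ and $|\rho|\geq n$.
\end{itemize}
Let $\Ext(w)$ be the set of outcomes of generic sequences of $w$-conditions. Let $\Ext(w,p)$ be the set of outcomes of those which have a term extending $p$.
\end{defn}

Given $p$ and a real with a level, some finite variant of that real lies outside $D_p$, and can be added to $A_p$. Only countably many reals have a level. So Lemmas \ref{decide} and \ref{codestep} show that $\Ext(w,p)\neq\emptyset$ for every $w$-condition $p$.

\begin{cor}\label{onestep}
If $x\in\Ext(w)$ and $\ell_w(X)=\beta$, then $E_\beta(x)\leq_T X\oplus x$.
\end{cor}

\begin{proof}
Let $x=y\cat w$ be the outcome of the generic sequence $(p_i)$, and let $X^*\in A_{p_i}$ be a finite variant of $X$. From $X\oplus x$ we can list the outputs of the axioms of $y$ beyond $s_{p_i}$ that apply to $X^*$. These outputs have unbounded length. By Definition \ref{forcingdef}(3) and Lemma \ref{truth}, each is an initial segment of $E_\beta(x)$.
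\end{proof}

\section{Iterating backwards}

We now want points $x$ such that, for every $n$, the conclusion of Corollary \ref{onestep} holds for $S^nx$ over $S^{n+1}x$. Such an iteration has no first step. We construct the space of these points by recursion on the topologies $\tau_\beta$ instead.

\begin{defn}[Colors]
A \textbf{color} is a pair $\kappa=(s,c)$, where $s$ is a stem and $c\subseteq2^\omega$ is clopen. A condition $p$ has color $\kappa$ if $s_p=s$, $A_p\subseteq c$ and $D_p\cap c=\emptyset$. For $B\subseteq\X$, let
\[
\kappa^*B=\{w:\Ext(w,p)\subseteq B\text{ for some $w$-condition $p$ of color }\kappa\}.
\]
\end{defn}

There are countably many colors, and every condition has one. Two $w$-conditions of the same color have a common extension of that color, obtained by taking unions. Consequently,
\begin{equation}\label{meet}
\kappa^*(B\cap B')=\kappa^*B\cap\kappa^*B'.
\end{equation}
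Also $\kappa^*\emptyset=\emptyset$. We write $\Ext(W)=\bigcup_{w\in W}\Ext(w)$, and $\cl_\beta$ for closure in $\tau_\beta$.

\begin{lem}\label{lsc}
Let $\beta\leq\delta$. If $\Gamma$ is a $\beta$-description and $\Ext(w)$ meets $[\Gamma]$, then there are a color $\kappa$ and a $\beta$-description $\Delta$ with $w\in[\Delta]\subseteq\kappa^*[\Gamma]$. Consequently, for every $W\subseteq\X$,
\[
\Ext(\cl_\beta W)\subseteq\cl_\beta\Ext(W).
\]
\end{lem}

\begin{proof}
For the first assertion we may assume $\beta<\delta$. By Lemma \ref{truth}, some $w$-condition forces $\Gamma$. By Lemma \ref{lower}, we may take it to be $(s,D,A_J(w))$, where $J$ is $\beta$-low and $w\in V(J)$. Let $\kappa=(s,c)$ be a color of this condition. Then $V(J)\cap U(s,c,J,\Gamma)$ is a $\tau_\beta$-neighborhood of $w$, and it is included in $\kappa^*[\Gamma]$, by Lemmas \ref{open} and \ref{truth}.

If in addition $w\in\cl_\beta W$, then $[\Delta]$ contains some $w'\in W$, and $\Ext(w')$ meets $[\Gamma]$. This gives the second assertion.
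\end{proof}

\begin{defn}[The spaces $\Omega_\beta$]
Let $\Omega_0=\X$. Given $\Omega_\beta$, let $G_\beta$ be the set of its points that do not lie on the boundary, in the space $(\Omega_\beta,\tau_\beta)$, of any set defined by a fact of rank $\beta$. Put
\[
\Omega_{\beta+1}=\cl_{\beta+1}\bigcup_{m\geq0}\Ext^m(G_\beta).
\]
For limit $\lambda\leq\delta$, put $\Omega_\lambda=\bigcap_{\beta<\lambda}\Omega_\beta$. We write $\Omega$ for $\Omega_\delta$, with the topology $\tau_\delta$.
\end{defn}

Each $\Omega_\beta$ is $\tau_\beta$-closed, and hence Polish. Boundaries of closed sets are nowhere dense, so $G_\beta$ is $\tau_\beta$-dense in $\Omega_\beta$. The definition of $G_\beta$ also gives the following.
\begin{quote}
$(*)$ If $\Gamma$ is a $(\beta+1)$-description and $x\in G_\beta\cap[\Gamma]$, then there is a $\beta$-description $\Delta$ with $x\in[\Delta]\cap\Omega_\beta\subseteq[\Gamma]$.
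\end{quote}

\begin{lem}\label{stationary}
For every $\beta\leq\delta$:
\begin{enumerate}
\item $\Omega_\beta$ is a $\tau_\gamma$-dense subset of $\Omega_\gamma$, for each $\gamma\leq\beta$;
\item $\Ext(\Omega_\beta)$ is a $\tau_\beta$-dense subset of $\Omega_\beta$.
\end{enumerate}
In particular, $\Omega$ is nonempty.
\end{lem}

\begin{proof}
We use induction on $\beta$. For $\beta=0$, note that $\Ext(w,(s,\emptyset,\emptyset))$ is nonempty for all $w$ and $s$.

Assume the lemma for $\beta$, and let $W=\bigcup_m\Ext^m(G_\beta)$. By (2) we have $W\subseteq\Omega_\beta$. So $G_\beta\subseteq\Omega_{\beta+1}\subseteq\Omega_\beta$, which gives (1) for $\beta+1$. Since $\Ext(W)\subseteq W$, Lemma \ref{lsc} gives $\Ext(\Omega_{\beta+1})\subseteq\Omega_{\beta+1}$.

As $W=G_\beta\cup\Ext(W)$, for density it is enough to show $G_\beta\subseteq\cl_{\beta+1}\Ext(G_\beta)$. By Lemma \ref{lsc}, $\Ext(\Omega_\beta)\subseteq\cl_\beta\Ext(G_\beta)$. So $\Ext(G_\beta)$ is a $\tau_\beta$-dense subset of $\Omega_\beta$. By $(*)$, it meets every $\tau_{\beta+1}$-neighborhood of every point of $G_\beta$.

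Now let $\lambda$ be a limit and $\gamma<\lambda$. Clause (1) follows by the usual Mittag-Leffler argument. Choose $\gamma=\beta_0<\beta_1<\cdots$ cofinal in $\lambda$, and complete metrics $d_n$ for the spaces $(\Omega_{\beta_n},\tau_{\beta_n})$. By adding to each metric the previous one, arrange that $d_{n+1}\geq d_n$ on $\Omega_{\beta_{n+1}}$. Given $v_0\in\Omega_\gamma$ and $\varepsilon>0$, choose $v_{n+1}\in\Omega_{\beta_{n+1}}$ with $d_n(v_n,v_{n+1})<\varepsilon2^{-n-1}$. For each $n$, the sequence $(v_m)_{m\geq n}$ converges in $\Omega_{\beta_n}$. All these limits agree, since they are limits in $\tau_0$. The common limit lies in $\Omega_\lambda$ and is within $\varepsilon$ of $v_0$ in $d_0$.

For (2), the inclusion $\Ext(\Omega_\lambda)\subseteq\Omega_\lambda$ is immediate. For each $\gamma<\lambda$, the set $\Ext(\Omega_\lambda)$ is $\tau_\gamma$-dense in $\Omega_\gamma$, by (1), Lemma \ref{lsc} and the inductive hypothesis. Every basic $\tau_\lambda$-open set is $\tau_\gamma$-open for some $\gamma<\lambda$, so (2) follows.
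\end{proof}

\begin{cor}\label{omega}
\begin{enumerate}
\item If $x\in\Omega$ and $\ell_{Sx}(X)=\beta$, then $X\oplus x\equiv_T E_\beta(x)$.
\item $S$ maps $\Omega$ continuously onto $\Omega$, and preimages of comeager sets under this map are comeager.
\end{enumerate}
\end{cor}

\begin{proof}
(1) We have $X\oplus x\leq_T E_\beta(x)$ by (T2). Consider the statement that $E_\beta(x)\leq_T X\oplus x$ for every $X$ of level $\beta$ over $Sx$. By (T1) and (T2), it is a fixed arithmetic property of $E_\beta(x)$. So for some $k$ its truth value is computable from $E_{\beta+k}(x)$, uniformly in $x$, and it defines a $\tau_\delta$-clopen set. By Corollary \ref{onestep} this set includes $\Ext(\Omega)$, which is dense in $\Omega$.

(2) The map $S$ is $\tau_\delta$-continuous by (T2), and it takes the dense set $\Ext(\Omega)$ onto the closed set $\Omega$. So $S(\Omega)=\Omega$. Let $O\subseteq\Omega$ be dense open, and suppose $[\Gamma]$ meets $\Omega$. Then $[\Gamma]$ meets $\Ext(w)$ for some $w\in\Omega$. By Lemma \ref{lsc}, it also meets $\Ext(w')$ for some $w'\in O$. Hence $\Omega\cap S^{-1}O$ is dense open in $\Omega$.
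\end{proof}

\section{Preserving $\omega_1$}

It remains to arrange that $f_j(x)$ has a level over $x$, for most $x\in\Omega$. We will take $\delta$ to be the $\omega_1$ of an inner model, and use a chain condition to bound the ranks of the facts needed to determine $f_j(x)$.

\subsection*{The chain condition}

\begin{defn}[Large sets]
We define when $B\subseteq\X$ is \textbf{$\vec\kappa$-large}, by recursion on the length of a finite sequence $\vec\kappa$ of colors. For the empty sequence, this means that $\Omega\subseteq B$. The set $B$ is $(\kappa\cat\vec\kappa)$-large if $\kappa^*B$ is $\vec\kappa$-large. A set is \textbf{large} if it is $\vec\kappa$-large for some $\vec\kappa$.
\end{defn}

\begin{lem}\label{large}
\begin{enumerate}
\item For each $\vec\kappa$, the $\vec\kappa$-large sets form a proper filter containing $\Omega$.
\item If $B$ is large, then $S^m(B\cap\Omega)=\Omega$ for all sufficiently large $m$.
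\item If $\Gamma$ is a description and $[\Gamma]$ meets $\Omega$, then $[\Gamma]$ is large.
\end{enumerate}
\end{lem}

\begin{proof}
Clause (1) follows by induction on the length of $\vec\kappa$. We use \eqref{meet}, the equation $\kappa^*\emptyset=\emptyset$, and the inclusion $\Omega\subseteq\kappa^*\Omega$, which holds because $\Ext(\Omega)\subseteq\Omega$.

For (2), observe that $\kappa^*B\cap\Omega\subseteq S(B\cap\Omega)$. By induction, if $B$ is $\vec\kappa$-large, then $S^m(B\cap\Omega)=\Omega$ for $m=|\vec\kappa|$. The same then holds for all larger $m$.

We prove (3) for $\beta$-descriptions by induction on $\beta$. Limit stages are trivial. For $\beta=0$, we show that every nonempty $[\Gamma]$ is large, by induction on an $m$ such that $\Gamma$ mentions only coordinates less than $m$. If $m=0$, then $[\Gamma]=\X$. Otherwise, let $s$ be a stem forcing the facts in $\Gamma$ about coordinate $0$, and let $\Delta=\{(n,i,u):(n+1,i,u)\in\Gamma\}$. Then $[\Delta]$ is large and $[\Delta]\subseteq(s,\emptyset)^*[\Gamma]$, so $[\Gamma]$ is large.

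Now assume (3) for $\beta$. If $\Gamma$ is a $(\beta+1)$-description and $[\Gamma]$ meets $\Omega$, then $[\Gamma]$ meets some $\Ext^m(G_\beta)$. We show by induction on $m$ that this last property implies largeness, for all $(\beta+1)$-descriptions at once. If $m=0$, take $\Delta$ as in $(*)$. By Lemma \ref{stationary}(1), $[\Delta]$ meets $\Omega$, so it is large. Since $[\Gamma]\supseteq[\Delta]\cap\Omega$, so is $[\Gamma]$. If $[\Gamma]$ meets $\Ext(w)$ with $w\in\Ext^m(G_\beta)$, then Lemma \ref{lsc} gives a color $\kappa$ and a $(\beta+1)$-description $\Delta$ with $w\in[\Delta]\subseteq\kappa^*[\Gamma]$. By induction $[\Delta]$ is large, and hence so is $[\Gamma]$.
\end{proof}

\subsection*{Choosing the data}

From here on we assume $\AD$.

\begin{lem}\label{bound}
Given $z$ and a sequence $\vec f=(f_j)_{j\in\omega}$ of functions from $2^\omega$ to $2^\omega$, the remaining data can be chosen so that, for comeager many $x\in\Omega$, every $f_j(x)$ has a level over $x$.
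\end{lem}

\begin{proof}
Let $M$ be the class of sets hereditarily ordinal definable from the two parameters $z$ and $\vec f$. It is an inner model of $\mathsf{ZFC}$. The set $R=2^\omega\cap M$ is wellorderable, and so countable. Hence $\delta=\omega_1^M$ is countable. Choose $(\iota_\beta)_{\beta<\delta}$ in $M$, along with a wellordering of the descriptions. Each $H:\delta\to R$ now determines a space $\Omega^H$, uniformly definable from $H$, $z$ and these objects.

\emph{A name for $\vec f$.} Fix $H$ and $j,k\in\omega$. Say that a description $\Gamma$ \textbf{has value} $b\in\{0,1\}$ if $[\Gamma]\cap\Omega^H$ is nonempty, and $f_j(x)(k)=b$ for comeager many $x$ in this set. Go through the descriptions in order, selecting $\Gamma$ if it has a value and $[\Gamma]\cap\Omega^H$ misses $[\Delta]$ for every $\Delta$ selected earlier. By the Baire property, every nonempty open subset of $\Omega^H$ includes a set $[\Gamma]\cap\Omega^H$ where $\Gamma$ has a value. So the selected sets cover a dense open subset of $\Omega^H$.

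By Lemma \ref{large}, each selected set is large, and for each $\vec\kappa$ at most one of them is $\vec\kappa$-large. Let $\nu^H(j,k,\vec\kappa)=(\Gamma,b)$ if $\Gamma$ is selected for $j,k$, has value $b$, and $[\Gamma]$ is $\vec\kappa$-large. If there is no such $\Gamma$, let $\nu^H(j,k,\vec\kappa)=0$. Then, for comeager many $x\in\Omega^H$, and all $j,k,b$,
\begin{equation}\label{name}
f_j(x)(k)=b\iff(\exists\vec\kappa)(\exists\Gamma)\,\bigl[\nu^H(j,k,\vec\kappa)=(\Gamma,b)\text{ and }x\in[\Gamma]\bigr].
\end{equation}
Coding triples by numbers, we regard $\nu^H$ as a function on $\omega$. Its values lie in a fixed countable subset of $M$. The map $H\mapsto\nu^H$ is ordinal definable from $z$ and $\vec f$.

\emph{Putting the name into $M$.} Let $C$ be the set of functions $h\in M$ from ordinals less than $\delta$ into $R$, ordered by extension. In $M$, the set $C$ is countably closed and has the same size as $R$. In particular, it is really countable. Let $\mathcal H$ be the set of $H:\delta\to R$ all of whose proper initial segments lie in $C$. Give it the topology with basis $N_h=\{H\in\mathcal H:h\subset H\}$ for $h\in C$. Each $N_h$ is nonempty. A cofinal $\omega$-sequence in $\delta$ identifies $\mathcal H$ with the space of paths through a countable tree, so $\mathcal H$ is Polish.

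Let $C_n$ be the set of $h\in C$ such that $H\mapsto\nu^H(n)$ is constant on a comeager subset of $N_h$, and let $v(n,h)$ be this constant. The set $C_n$ is closed under extension, and it is dense in $C$ by the Baire property. The function $v$ is a subset of $M$ that is ordinal definable from $z$ and $\vec f$, so $v\in M$. By countable closure in $M$, there is an $h\in\bigcap_nC_n$. The function $\nu(n)=v(n,h)$ belongs to $M$, and $\nu^H=\nu$ for comeager many $H\in N_h$. Also, comeager many $H$ map onto $R$. Fix an $H$ with both properties.

\emph{Bounding the level.} Since $\nu\in M$ and $\delta=\omega_1^M$, there is a $\beta<\delta$ such that all descriptions occurring in $\nu$ are $\beta$-descriptions. Coding them by means of $\iota_\beta$ turns $\nu$ into a real of $M$. This real is $H(\gamma)$ for some $\gamma<\delta$. By \eqref{name}, (T1) and (T2), for comeager many $x\in\Omega^H$ and all $j$,
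\[
f_j(x)\leq_T H(\gamma)\oplus F_\beta(x)\leq_T E_{\max(\beta,\gamma)}(x).\qedhere
\]
\end{proof}

\section{Putting the pieces together}

\begin{proof}[Proof of Theorem \ref{chain}]
Choose the data as in Lemma \ref{bound}. The countably many sets $\{x\in\Omega:\ell_x(f_j(x))=\beta\}$ have the Baire property. So there is a comeager $G\subseteq\Omega$ on which every map $x\mapsto\ell_x(f_j(x))$ is defined and locally constant, in the relative topology.

By Corollary \ref{omega}(2), comeager many $x\in\Omega$ satisfy $S^nx\in G$ for all $n$. By Lemma \ref{large}(2) and (3), for every nonempty open $O\subseteq\Omega$ and every $n$, the set $\Omega\cap\bigcup_{m\geq n}S^{-m}O$ is dense open in $\Omega$. So for comeager many $x$, the sequence $(S^mx)$ enters every nonempty open subset of $\Omega$ infinitely often. Fix an $x$ with both properties, and put
\[
x_n=S^nx,\qquad E_{n,\beta}=E_\beta(x_n).
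\]
Then $x_{n+1}\leq_T x_n\leq_T E_{n,\beta}$, and clause (3) holds by the choice of $x$. By (T1) and (T2), we have $\beta<\omega_1^{E_{n,\beta}}$, and $(E_{n,\gamma})'\leq_T E_{n,\beta}$ for $\gamma<\beta$. In particular, $E_{n,\beta}$ has $n$-level $\beta$, and its jump has $n$-level $\beta+1$.

Clause (2) for $m=n+1$ is Corollary \ref{omega}(1). For $m>n+1$ use induction on $m-n$: the real $X\oplus x_{n+1}\equiv_T E_{n+1,\beta}$ has $(n+1)$-level $\beta$, so $X\oplus x_n\equiv_T X\oplus x_{n+1}\oplus x_n\equiv_T E_{n,\beta}$. Taking $X$ recursive gives $x_n\equiv_T E_{n,0}\geq_T z$. Finally, by (2) and (T2),
\[
E_{n,\beta+1}\equiv_T(E_{n+1,\beta})'\oplus x_n\leq_T(E_{n,\beta})'\leq_T E_{n,\beta+1},
\]
which completes (1).
\end{proof}

For the arithmetic and hyperarithmetic successors we need two classical results. The first is due to Enderton and Putnam \cite{EndertonPutnam}: if $Y$ computes every finite jump of $X$, then $X^{(\omega)}\leq_T Y''$. The second is Spector's criterion \cite[II.7]{Sacks}: if $X\leq_hY$, then $\omega_1^X\leq\omega_1^Y$, and the inequality is strict iff $\KO^X\leq_hY$.

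\begin{proof}[Proof of Theorem \ref{main}]
If $f\in\F_r$, then $K_r\circ f$ belongs to $\F_r$ and lies strictly above $f$. Let $(f_j)$ be any sequence of members of $\F_r$. By the cone theorem, there is a $z$ that witnesses $f_j\in\F_r$ for every $j$, and above which each statement $f_i(x)\leq_rf_j(x)$ has a constant truth value. Apply Theorem \ref{chain}. For each $j$, take $m>0$ with $\beta_{j,m}=\beta_{j,0}$. Then
\begin{equation}\label{values}
f_j(x_0)\leq_T E_{0,\beta_{j,0}}\equiv_T f_j(x_m)\oplus x_0\leq_r f_j(x_0).
\end{equation}
Hence $\beta_{i,0}\leq\beta_{j,0}$ implies $f_i\preceq_rf_j$. Since the sequence was arbitrary, $\preceq_r$ is linear on $\F_r$ and has no infinite strictly descending sequence.

To deduce wellfoundedness from $\DCR$ alone, fix $f\in\F_r$. If $g\in\F_r$ and $g\preceq_rf$, then $g(x)\leq_TK_r(f(x))$ on a cone. So there are a pointed perfect tree $P$ and an index $e$ with $g(x)=\Phi_e^{K_r(f(x))}$ for all paths $x$ through $P$. Let $P[x]$ be the path that branches according to $x$, so that $P[x]\equiv_Tx$ when $x\geq_TP$. Then $g$ is equivalent to $x\mapsto\Phi_e^{K_r(f(P[x]))}$, a function determined by the real $(P,e)$. Thus a nonempty set of functions below $f$ with no least element would yield, by $\DCR$, a strictly descending sequence.

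It remains to identify successors. Suppose $f,g\in\F_r$ and $g\not\preceq_rf$. Apply the first paragraph to a sequence containing $f$, $g$ and $K_r\circ f$. Let $\beta$ and $\gamma$ be the $0$-levels of $f(x_0)$ and $g(x_0)$. By \eqref{values},
\[
f(x_0)\equiv_rE_{0,\beta},\qquad g(x_0)\equiv_rE_{0,\gamma},\qquad\beta<\gamma.
\]
By the choice of $z$, it is enough to show that $K_r(f(x_0))\leq_rg(x_0)$.

\emph{Case 1: $r=T$.} We have $f(x_0)'\equiv_TE_{0,\beta+1}\leq_Tg(x_0)$.

\emph{Case 2: $r=a$.} For each $k$, we have $E_{0,\beta+k}\equiv_T(E_{0,\beta})^{(k)}\leq_af(x_0)$. So $\gamma\geq\beta+\omega$, and $E_{0,\gamma}$ computes every finite jump of $E_{0,\beta}$. By the Enderton--Putnam theorem, $f(x_0)^{(\omega)}\leq_ag(x_0)$.

\emph{Case 3: $r=h$.} The ordinals $\omega_1^{f(x_n)}$ are nonincreasing in $n$. The conclusions of Theorem \ref{chain} survive the deletion of finitely many initial $x_n$. Making such a deletion before defining $\beta$ and $\gamma$, we may assume that these ordinals all equal some $\alpha$. If $\gamma\geq\alpha$, then $\omega_1^{g(x_0)}>\gamma\geq\omega_1^{f(x_0)}$, and Spector's criterion finishes the proof.

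Suppose instead that $\gamma<\alpha$, and put $Z_n=E_{n,\beta}$. For each $n$ there is an $m>n$ with $Z_n\equiv_Tf(x_m)\oplus x_n$. So $Z_n\leq_hf(x_n)$ and $\omega_1^{Z_n}=\alpha$. Also $Z_{n+1}\oplus x_n\equiv_TZ_n$. We show by induction on $\eta\leq\gamma$ that
\[
E_{n,\eta}\leq_TZ_n^{(\eta+1)}\quad\text{for all }n.
\]
These iterated jumps have well-defined degrees, since $\eta+1<\alpha$. Let $X=Z_{n+1}^{(\eta+1)}$. It is hyperarithmetic in $f(x_{n+1})$, and hence computable from $\KO^{f(x_{n+1})}$, so it has an $(n+1)$-level $\xi$. For $\zeta<\eta$, the inductive hypothesis gives $E_{n+1,\zeta}\leq_TZ_{n+1}^{(\zeta+1)}<_TX$. Therefore $\xi\geq\eta$, and
\[
E_{n,\eta}\leq_TE_{n,\xi}\equiv_TX\oplus x_n\leq_TZ_n^{(\eta+1)}.
\]
Taking $n=0$ and $\eta=\gamma$, we obtain $g(x_0)\leq_hf(x_0)$. This contradicts $g\not\preceq_hf$, and completes the proof.
\end{proof}

\end{document}
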